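\documentclass[11pt, leqno]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\V}{\mathcal{V}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ds}{\mathscr{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Wb}{\mathbb{W}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Pf}{\mathfrak{P}}
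\newcommand{\pf}{\mathfrak{p}}
\newcommand{\wh}{\widehat}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\RG}{\mathbb{R}\Gamma}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sp}{\mathrm{Sp}}
\renewcommand{\sp}{\mathrm{sp}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\Ext}{\mathrm{Ext}}

\title{Overholonomicity of Overconvergent $F$-isocrystals\\ over $F$-finite Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that overconvergent $F$-isocrystals are overholonomic on every noetherian formal scheme locally having finite $p$-bases, with no finite type hypothesis over any base. On these formal schemes, holonomic complexes of Frobenius type are stable under localization, duality, tensor products, arbitrary pullbacks and projective pushforwards. The proof uses neither alterations nor semistable reduction.
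\end{abstract}
\tableofcontents

\section{Introduction}
Fix a complete discretely valued field $K$ of characteristic zero, with ring of integers $\V$ and perfect residue field $k$ of characteristic $p$, and a lift $\sigma$ to $\V$ of the $q$-th power map of $k$.

Berthelot's arithmetic $\D$-modules are meant to be the constructible coefficients of $p$-adic cohomology, and overconvergent $F$-isocrystals the lisse ones. The basic finiteness theorem says that lisse coefficients are constructible, that is, overholonomic. For varieties over $k$, Caro and Tsuzuki \cite{CT12} deduced it from Kedlaya's semistable reduction theorem \cite{Ked11}. Caro \cite{Car11} then proved Berthelot's conjectures \cite[5.3.6]{Ber02} on the stability of holonomicity for smooth projective formal schemes.

The rings of differential operators make sense whenever finite $p$-bases exist locally \cite{CV22}, but much less is known in this generality. Crew \cite{Cre06} treated the formal disc. Caro \cite{Car21} proved that the constant isocrystal $\O_\Pf(^\dag T)_\Qb$ is $\D^\dag$-coherent for $\Pf$ of finite type over $\V[[t]]$, and left this question open over $\V[[t_1,\dots,t_r]]$. The closest result to ours is due to Liu, who proved semistable reduction over $k[[t]]$ \cite{Liu26a} and deduced overholonomicity and six operations over this base \cite[Theorem 6.1.2, \S6.2]{Liu26b}. The arguments of Caro and Liu rest on de Jong's alterations over a base of dimension at most one. In another direction, Qin \cite{Qin26} constructs six operations on a large category of solid modules and reproves the finiteness of rigid cohomology, without comparing his objects with overholonomic ones.

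In this paper we remove the base altogether.

\subsection*{Main Results}
Call a $p$-adic formal $\V$-scheme \emph{$p$-smooth} if it is noetherian, separated, flat and locally has finite $p$-bases. Examples are given by $\V[[t_1,\dots,t_r]]$, by $\V\langle x_1,\dots,x_r\rangle[[t]]$, by Cohen rings of $F$-finite fields, and by anything smooth over these. Every affine noetherian $F$-finite $k$-scheme embeds into a $p$-smooth formal scheme, by \cite[Remark 13.6]{Gab04}.

\begin{maintheorem}\label{thm:A}
Let $\Pf$ be $p$-smooth and let $T$ be a divisor of its special fiber $P$. Let $\E$ be a $\D^\dag_\Pf(^\dag T)_\Qb$-module, locally of finite presentation, which has a Frobenius structure and is holonomic on $\Pf-T$. Then $\E$ is coherent, holonomic and overholonomic over $\D^\dag_{\Pf,\Qb}$.
\end{maintheorem}

The hypothesis holds if $\E|_{\Pf-T}$ is locally the pushforward of an $\O$-coherent module from a regular closed subscheme. Thus \emph{overconvergent $F$-isocrystals are overholonomic on every $p$-smooth formal scheme}. For $\Pf$ of finite type over $\V[[t]]$ this is Liu's theorem, after the usual Mayer--Vietoris reduction to a divisorial boundary. The holonomicity assertion is the extension of Berthelot's Conjecture D \cite[5.3.6]{Ber02} to $p$-smooth formal schemes.

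Let $D^b_{\mathrm{hol},F}(\Pf)$ be the full triangulated subcategory of $D^b_{\mathrm{coh}}(\D^\dag_{\Pf,\Qb})$ generated by the holonomic modules which admit a Frobenius structure.

\begin{maintheorem}\label{thm:B}
On $p$-smooth formal schemes, the categories $D^b_{\mathrm{hol},F}$ are stable under the localizations $(^\dag T)$, under duality, under tensor products, under $u^!$ for every morphism $u$, of finite type or not, and under $u_+$ for every projective morphism $u$.
\end{maintheorem}

The method differs from that of \cite{CT12} and \cite{Liu26b}. Let $E$ be an $F$-isocrystal overconvergent along $f=0$. We show that its Spencer complex can be computed on a fixed neighborhood $|f|\ge\lambda$, and coherence follows by a Cartan--Serre argument. The obstruction is a compactly supported de Rham cohomology group of a polydisc. We kill it by factoring through a twist by a Dwork exponential with generic parameters. The twisted complex reduces to a single $(\varphi,\nabla)$-module on an annulus, to which the $p$-adic local monodromy theorem applies.

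Several ingredients are borrowed. Deforming an isocrystal by a highly ramified exponential is familiar from Kedlaya's Weil II \cite{Ked06b}, which follows Laumon and Katz. The descent of unipotence in \S\ref{ss:annuli} is the argument of \cite[\S5]{Ked06a}, and the coordinates in \S\ref{ss:spencer} are a local form of the Abhyankar trick of \cite{Ked05}. Section \ref{ss:generic} adapts the Berthelot--Kashiwara theorem and Berthelot's overconvergence criterion. The d\'evissages in \S\ref{ss:D} and \S\ref{ss:push} follow Caro \cite{Car09,Car11}.

\subsection*{Structure of the paper}
Section 2 sets up the local theory and describes holonomic modules generically. Section 3 proves the vanishing theorem on polydiscs. Section 4 deduces coherence, and Section 5 holonomicity. Section 6 treats the operations and completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\subsection*{Notations and conventions}
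\begin{itemize}
\item $\varpi$ is a uniformizer of $\V$, and $|p|=p^{-1}$. Frobenius structures refer to some power of $(q,\sigma)$, which we rename $(q,\sigma)$. Radii lie in $p^{\Qb}$. We put $\partial^{[\alpha]}=\partial^\alpha/\alpha!$, and $C$ denotes various constants.
\item Most of our spaces are filtered colimits of Banach spaces, called \emph{stages}. A map is \emph{bounded} if it sends each stage continuously to a stage. Completed tensor products are taken stagewise, over $K$ unless indicated.
\end{itemize}
We use four standard facts.
\begin{enumerate}[(F1)]
\item Finitely generated modules over a noetherian Banach algebra are Banach modules. Their submodules are closed, and linear maps between them are strict.
\item Suppose a vector space is a countable increasing union of Banach spaces in two ways. If the identity is bounded in one direction, it is bounded in the other (Baire and the open mapping theorem).
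\item Let $\M$ be the Berkovich spectrum of a strongly noetherian Banach $K$-algebra. For a Banach space $B$, let $\O_B$ be the sheaf on $\M$ induced by $V\mapsto\O(V)\hot B$, and extend this definition to colimits $B$. On a filtered intersection of closed rational subsets, $\O_B$ has no higher cohomology, and its sections are the colimit of $\O(V)\hot B$ over rational neighborhoods. This follows from Tate acyclicity \cite{Hub94} and the exactness of $\hot$.
\item Suppose a cover is obtained by extracting $N$-th roots $v_i$ of some coordinates. The de Rham complex of a connection is a direct summand of that of its pullback: it is the degree zero part for the gradings modulo $N$ with $\deg v_i=\deg dv_i=1$.
\end{enumerate}

\section{Arithmetic $\D$-modules with finite $p$-bases}
\subsection{Charts, strata and isocrystals}
\begin{definition}
A \emph{chart} is a noetherian, flat, $\varpi$-adically complete $\V$-algebra $A$ with elements $x_1,\dots,x_n$ inducing a $p$-basis of $R=A/\varpi$.
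\end{definition}
Then $R$ is regular, and a family is a $p$-basis if and only if its differentials form a basis of $\Omega^1_R$. The algebra $A$ is formally \'etale over $\V[x]$. Hence it carries operators $\partial_x^{[\alpha]}$ and a Frobenius lift $\varphi_x\colon x\mapsto x^q$, which is free with basis $x^\alpha$, $0\le\alpha_i<q$. The rings $A\langle z\rangle$, $A[[z]]$, $A\langle1/f\rangle$ and the completions of $A$ at primes of $R$ are again charts.

\begin{para}
A \emph{stratum} $(f;h,y)$ consists of $f\in A$ and a family $x'=(h_1,\dots,h_\nu,y_1,\dots,y_\delta)$ in $A$ inducing a $p$-basis of $R[1/f]$. We put $Y=V(h)\subset\Spec R[1/f]$ and let $Z$ be its closure in $\Spec R$. For $\lambda\le1$ we put
\[
A_\lambda=A_K\langle\lambda/f\rangle,\qquad \O_\lambda=A_\lambda/(h),\qquad \O^\dag=\varinjlim\nolimits_{\lambda<1}\O_\lambda,
\]
with the quotient norms $\|\cdot\|_\lambda$. The stratum is \emph{open} if $\nu=0$.
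\end{para}

\begin{lemma}\label{lem:est}
There is a constant $C$ such that the following hold for $\lambda<1$ close to $1$.
\begin{enumerate}[(i)]
\item On $A_\lambda$ we have $\|\partial_{x'}^{[\alpha]}\|\le\lambda^{-C|\alpha|}$. Elements of $A$ vanishing on $Z$ have norm at most $|\varpi|\lambda^{-C}$ in $\O_\lambda$.
\item For $0<\epsilon<1$ there is $\lambda'<1$ with $\|a\|_{\lambda'}\le\|a\|_1^{1-\epsilon}\|a\|_\lambda^\epsilon$ for all $a\in\O_\lambda$.
\item The Frobenius lift $\varphi\colon x'\mapsto x'^q$ maps $\O_\lambda$ to $\O_{\lambda^{1/q}}$, which is free over it with basis $y^\alpha$, $0\le\alpha_i<q$. For $a\in A$ we have $\|\varphi(a)-a^q\|\le|\varpi|\lambda^{-C}$.
\item For $\varrho<\lambda^C$, the map $\iota(a)=\sum(-h)^\alpha\partial_h^{[\alpha]}a$ identifies the Tate algebra $\O_\lambda\langle h/\varrho\rangle$ with the localization $A_\lambda\langle h/\varrho\rangle$. The $\partial_{h_i}$ kill $\iota(\O_\lambda)$.
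\end{enumerate}
\end{lemma}
\begin{proof}
(i) Expanding $1/f(x+X)$ gives $\|\partial_x^{[\alpha]}\|\le\lambda^{-|\alpha|}$. The Jacobian $J$ of $x'$ divides some $f^l+\varpi a$, so $\|J^{-1}\|_\lambda\le\lambda^{-l}$. By formal inversion, $\partial_{x'}^{[\alpha]}$ is a combination of the $\partial_x^{[\beta]}$, $|\beta|\le|\alpha|$, with coefficients in $J^{-2|\alpha|}A$. For the second claim, a fixed power of $f$ multiplies the ideal of $Z$ into $(h,\varpi)$.

(ii) Let $X>\|a\|_\lambda$. Write $a=\sum_i\varpi^ia_if^{-n_i}$ with $a_i\in A$, $n_i\ge0$ and $|\varpi|^i\lambda^{-n_i}\le X$. Let $X_1=|\varpi|^{i_0}$ satisfy $\|a\|_1\le X_1\le X$. The terms with $i\ge i_0$ have $\lambda^\epsilon$-norm at most $X_1^{1-\epsilon}X^\epsilon$. The number of the other terms and their pole orders are $O(\log(X/X_1))$. Their sum lies in $\varpi^{i_0}(A/h)[1/f]$. Each division by $\varpi$ raises the pole order by a bounded amount, since $R/(h)$ has bounded $f$-power torsion. So this sum is $\varpi^{i_0}a'f^{-l}$ with $a'\in A$ and $l=O(\log(X/X_1))$, and the claim follows.

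(iii) The lift is
\begin{equation}\label{eq:frob}
\varphi(a)=\sum\nolimits_\alpha\varphi_x(\partial_{x'}^{[\alpha]}a)\,(x'^q-\varphi_x(x'))^\alpha .
\end{equation}
By (i), it differs from $\varphi_x$ by an operator of norm at most $|\varpi|\lambda^{-C}$. The monomials $x'^\alpha$ form a basis of $A_{\lambda^{1/q}}$ over $\varphi_x(A_\lambda)$, with coordinate maps of norm at most $\lambda^{-C}$, because the transition matrix from the $x^\alpha$ is invertible over $R[1/f]$. So they remain a basis over $\varphi(A_\lambda)$. Now reduce modulo $h$.

(iv) The inverse is $a\mapsto\sum(\partial_h^{[\alpha]}a\bmod h)\,h^\alpha$. Both series converge by (i).
\end{proof}

\begin{para}\label{par:isoc}
An \emph{$F$-isocrystal} on the stratum is a finitely generated $\O^\dag$-module $E$ with an integrable connection and a horizontal isomorphism $\varphi^*E\simeq E$.

Such a module is projective. Indeed, let $Y$ be connected. The saturation of a nonzero Fitting ideal has a nonzero reduction which is stable under all differential operators. This reduction is generated by $p^m$-th powers for every $m$, so it is the unit ideal. By Lemma \ref{lem:est}(ii), so is the Fitting ideal. We write $E_\lambda$ for a finite projective model over $\O_\lambda$.

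The connection is overconvergent by Dwork's trick: pullback by $\varphi$ improves a radius of convergence $\eta$ of the Taylor series to $\min(\eta^{1/q},p\eta)$. As usual, Taylor series identify the pullbacks of $E$ along maps congruent modulo $\varpi$. In particular the notion does not depend on $y$.
\end{para}

\subsection{Holonomic modules}
\begin{para}\label{par:D}
At level $m$, put $\partial^{\langle\alpha\rangle}=\lfloor\alpha/p^m\rfloor!\,\partial^{[\alpha]}$. Let $D_m$ be the ring of series $\sum a_\alpha\partial_x^{\langle\alpha\rangle}$ with $a_\alpha\to0$ in $A_K$, and put
\[
D^\dag=\varinjlim D_m,\qquad D_{m,\lambda}=A_\lambda\hot_AD_m,\qquad D^\dag(f)=\varinjlim D_{m,\lambda}.
\]
The rings $D_m$, and $D_{m,\lambda}$ for $\lambda=p^{-1/p^l}$ with $l>m$, are noetherian. The maps $D_m\to D_{m+1}$ are flat. Thus $D^\dag$ is coherent, and its finitely presented modules correspond to coherent sheaves of $\D^\dag_\Qb$-modules. See \cite[\S\S3--4]{Ber96}, whose proofs of these facts use only the above description and the noetherianity of $A$, and \cite{CV22} for the setting of $p$-bases.

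The functor $\varphi_x^*$ is a Morita autoequivalence of $D^\dag$. Indeed, $\varphi_x^*D^\dag$ is a finite free right module, and the map from $D^\dag$ to its endomorphism ring is obtained by applying $A\hot_{\V\langle x\rangle}-$ to Berthelot's isomorphism for $\V\langle x\rangle$ \cite[\S4]{Ber00}. The trace on top forms then identifies the left and right versions of $\varphi_x^*$, so $\varphi_x^*$ commutes with duality, as in \cite{Vir00}. It also commutes with localization, and it is independent of the Frobenius lift by Taylor series.
\end{para}

\begin{para}\label{par:hol}
Let $M$ be a coherent $D^\dag$-module. A presentation defines $D_m$-modules $M_m$ for large $m$. We call $M$ \emph{holonomic} if $\Ext^i(M,D^\dag)=0$ for $i<n$. For modules with Frobenius structure on smooth formal schemes this is Berthelot's notion \cite{Vir00}.

Filtering $D_m$ by powers of $\varpi$ and then by order gives a commutative Gorenstein ring, of dimension bounded independently of $m$. By \cite{Bjo89}, $D_m$ is Auslander--Gorenstein, and the least $i$ with $\Ext^i(M_m,D_m)\neq0$ is the codimension of the characteristic variety of a lattice modulo $\varpi$. Hence:
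\begin{itemize}
\item $M$ is holonomic if and only if this codimension is at least $n$ for some $m$, or equivalently for all large $m$;
\item holonomicity is stable under coherent subquotients and extensions, and the dual of a holonomic module is bounded with holonomic cohomology;
\item holonomicity can be tested on the completions of $A$ at maximal ideals.
\end{itemize}
For the last point, characteristic varieties commute with completion, and the supports of $\bigoplus_{i<n}\Ext^i(M_m,D_m)$ form a decreasing sequence of closed sets.
\end{para}

\begin{para}[Spreading relations]\label{par:spread}
Put $U=\Spf A\langle1/f\rangle$. Let $M$ be a $D^\dag(f)$-module with a finite column of generators $\mathbf e$ and a finite relation matrix $\mathsf P$. Suppose that an operator $\xi$ of finite order satisfies $\xi\mathbf e=Q\mathbf e$ in $M_m|_U$, where $Q$ is a matrix of level $m$ and norm less than $\epsilon$. Then such a relation holds over $D_{m,\lambda}$, with $\|Q\|_\lambda<\epsilon$, for $\lambda$ close to $1$. Indeed, write $\xi=Q+Q'\mathsf P$, replace $Q'$ by a close approximation of finite order over $A_K[1/f]$, and apply Lemma \ref{lem:est}(ii) to $\xi-Q'\mathsf P$. Taking $\xi=1$ shows that $M|_U=0$ implies $M=0$.
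\end{para}

\begin{lemma}\label{lem:bc}
The ring $D^\dag(f)$ is flat over $D^\dag$. Let $M$ be a finitely presented $D^\dag(g)$-module which is coherent over $D^\dag$. Then its two systems of stages are equivalent. Moreover $D^\dag(f)\otimes_{D^\dag}M=M$ if $f$ divides $g$, and $D^\dag_{A'}\otimes_{D^\dag}M=D^\dag_{A'}(g)\otimes_{D^\dag(g)}M$ if $A'$ is a completed localization of $A$.
\end{lemma}
\begin{proof}
For a finitely generated $D_m$-module $N$, the module $D_{m,\lambda}\otimes N$ is the cokernel of $f^{p^l}T-p$ on $N\langle T\rangle$. This operator is injective, as one sees on the lowest term, so the functor is exact.

By (F1), the images in $M$ of the finite level models are Banach spaces, and the kernels die at a later level. The two systems are then equivalent by (F2). The last assertions follow by applying $A_\lambda\hot_A-$ or $A'\hot_A-$ to both systems.
\end{proof}

\subsection{Generic structure}\label{ss:generic}
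\begin{para}
Fix a stratum and put $\Ds=D^\dag(f)$. By the proof of Lemma \ref{lem:est}(i), $\Ds$ has the same description in the coordinates $(h,y)$. Let $\Ds_Y$ be the analogous ring built from $\O^\dag$ and $\partial_y$. Then \ref{par:spread} also holds for $\Ds_Y$. The elements of $\Ds/\Ds h$ are uniquely written as $\sum\partial_h^{[\alpha]}P_\alpha$, where $P_\alpha\to0$ geometrically in a stage of $\Ds_Y$. For a $\Ds_Y$-module $N$ and an $F$-isocrystal $E$, put
\[
i_+N=(\Ds/\Ds h)\otimes_{\Ds_Y}N,\qquad \sp_+E=(\Ds/\Ds h)\otimes_{\O^\dag[\partial_y]}E .
\]
The module $\sp_+E$ is finitely presented over $\Ds$. The $h_i$ act by shifting the coefficients $P_\alpha$, so their Koszul complex on $i_+N$ is a resolution of $N$.
\end{para}

\begin{lemma}\label{lem:kash}
Let $M$ be a finitely presented $\Ds$-module such that $M|_U$ is supported on $Y$. Then $N=\{v\in M:hv=0\}$ is finitely presented over $\Ds_Y$, and $M=i_+N$. The module $M|_U$ is holonomic if and only if $N|_U$ is, and Frobenius structures on $M$ and $N$ correspond.
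\end{lemma}
\begin{proof}
For large $m$, the $h_i$ are topologically nilpotent on $M_m|_U$. Since $h_i^{p^{m+1}}$ is central modulo $\varpi$, \ref{par:spread} shows that they are so on the large stages of $M$. Thus $\Pi=\sum_\beta\partial_h^{[\beta]}h^\beta$ converges on $M$. For $v\in M$ put $v_\alpha=\Pi(h^\alpha v)$. The Leibniz rule gives
\[
hv_\alpha=0,\qquad v=\sum(-1)^{|\alpha|}\partial_h^{[\alpha]}v_\alpha ,
\]
and all these series converge in a single stage. By (F1), $\Ds v$ is generated by finitely many $v_\alpha$. So $M$ is a quotient of some $(\Ds/\Ds h)^r$. The same argument shows that the kernel is generated by finitely many elements of $\Ds_Y^r$. This proves the first assertion.

On $U$, the functor $i_+$ is faithful, and exact by (F1). The Koszul resolution of $\Ds/\Ds h$ then shows that $\Ext^{i+\nu}(M|_U,D^\dag_U)$ is the pushforward of the $i$-th Ext module of $N|_U$. Finally, the kernel of $h$ on $\varphi^*M$ is $(h_1\cdots h_\nu)^{q-1}\varphi^*N$.
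\end{proof}

\begin{lemma}\label{lem:generic}
\begin{enumerate}[(i)]
\item For an $F$-isocrystal $E$ we have $\sp_+E=i_+E$.
\item In Lemma \ref{lem:kash}, suppose that $Y$ is irreducible, $M|_U$ is holonomic and $M$ has a Frobenius structure. After localizing at a multiple of $f$ which is not identically zero on $Y$, we have $M=\sp_+E$ for an $F$-isocrystal $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be finitely presented over $\Ds_Y$, with generators $\mathbf e$. Suppose that some $N_{m_0}|_U$ is a finite $\O_1$-module with convergent connection. We claim that $N=\O^\dag[\partial_y]\mathbf e$ and that $N$ is finite over $\O^\dag$.

For $m\ge m_0$, the map $N_{m_0}|_U\to N_m|_U$ is $D_m$-linear by continuity, hence bijective. So $\xi_i=\partial_{y_i}^{\langle p^l\rangle}$ makes $\mathbf e$ arbitrarily small in $N_m|_U$ for large $l\ge m$. By \ref{par:spread}, we get relations $\xi_i\mathbf e=Q_i\mathbf e$ with $\|Q_i\|_\lambda$ as small as we wish. Every operator $P$ of level $m$ can be written as $P_0+\sum P_i\xi_i$, where $\|P_i\|\le\|P\|$ and $P_0$ has order less than $p^l$ in each variable. By Lemma \ref{lem:est}(i), the norms are submultiplicative up to a constant independent of $\lambda$ near $1$. Iterating the division, we find that the image of level $m$ in $N$ is spanned over $\O^\dag$ by finitely many $\partial^\alpha\mathbf e$. It therefore equals $\O^\dag[\partial_y]\mathbf e$ for every $m$, and the claim follows.

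(i) Put $N=\Ds_Y\otimes_{\O^\dag[\partial_y]}E$. By the same continuity argument, $N_m|_U=E_1$. The claim shows that the split injection $E\to N$ is surjective.

(ii) Write $M=i_+N$, and let $\mathcal K$ be the completed fraction field of $\O_1$. The characteristic variety of $N_m|_U$ is conic of codimension at least $\delta$. So it lies in the zero section generically, and $\mathcal K\hot_{\O_1}N_m|_U$ has finite dimension. The transition maps between these spaces have dense image, so they are bijective for $m\ge m_0$, say. After shrinking $Y$, the module $N_{m_0}|_U$ is finite projective over $\O_1$. Its connection is convergent, since all levels act on its generic fiber. By the claim, $N$ is an $F$-isocrystal. Now use (i).
\end{proof}

\section{A vanishing theorem on polydiscs}
In this section we assume that $K$ contains an element $\pi$ with $\pi^{p-1}=-p$ and $\sigma(\pi)=\pi$.

\subsection{Dagger fields}
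\begin{para}\label{par:dagger}
Let $A$ be a chart and $\pf\in\Spec R$. Choose lifts $\tau$ in $A$ of a regular system of parameters of $R_\pf$, and lifts $b$ of a $p$-basis of its residue field $\kappa$. For all sufficiently divisible $g\notin\pf$, the triple $(g;\tau,b)$ is a stratum, dense in $V(\pf)$. The \emph{dagger field} at $\pf$ is
\[
L=\varinjlim L_j,\qquad L_j=A_K\langle\mu/g\rangle/(\tau),\quad j=(g,\mu),\quad\mu<1 .
\]
It is dense in a complete discretely valued field $\wh L$ with residue field $\kappa$, which has the Frobenius lift $b\mapsto b^q$. By Lemma \ref{lem:est}(ii), for all $j$ and $0<\epsilon<1$ there is $j'$ with
\begin{equation}\label{eq:interp}
\|a\|_{j'}\le|a|^{1-\epsilon}\|a\|_j^\epsilon\qquad(a\in L_j).
\end{equation}
This extends to $L_j\hot B$ by using an orthogonal basis of $B$. In particular, finitely many strict norm inequalities which hold over $\wh L$ hold over some $L_j$. So $L$ is a field, and invertibility can be tested over $\wh L$. By Krasner's lemma, finite extensions of $\wh L$ come from $L$. They satisfy \eqref{eq:interp} up to a constant factor.
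\end{para}

\begin{lemma}\label{lem:fet}
Let $\mathcal B$ be a strongly noetherian Banach $K$-algebra and $\mathcal C=\mathcal B\langle\tau_1/\varrho,\dots,\tau_l/\varrho\rangle/(g_1,\dots,g_l)$. If the Jacobian is invertible in $\mathcal C$ and $|\tau_i|<\varrho$ on $\M(\mathcal C)$, then $\mathcal C$ is finite \'etale over $\mathcal B$.
\end{lemma}
\begin{proof}
The spectral radius formula gives $\|\tau^\alpha\|\le\varrho^{|\alpha|}/2$ for large $|\alpha|$. So finitely many monomials generate $\mathcal C$, by successive approximation. It is \'etale by the Jacobian criterion \cite[\S1.7]{Hub96}.
\end{proof}

\subsection{Annuli}\label{ss:annuli}
Fix a colimit $B$ of Banach $K$-spaces. Let $G$ be a finite projective $\O_L$-module on a smooth Berkovich space over $K$, with an integrable $L$-linear connection. We write $\DR(G)$ for the de Rham complex of $G\otimes_{\O_L}\O_{L\hot B}$. An interval $I$ also denotes the annulus $|c|\in I$ over $K$.

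We use the local monodromy theorem \cite{And02,Meb02,Ked04} in the following form; see \cite[\S5]{Ked06a} for imperfect residue fields. \emph{A $(\varphi,\nabla)$-module over the Robba ring of $\wh L$ becomes unipotent after a finite extension of $\wh L$ and a substitution $c=\phi(u)$, where $\phi=u^l(1+\cdots)$ is an integral polynomial whose reduction has nonzero derivative.} One may take a polynomial because a separable extension of Laurent series fields is unchanged when $\phi$ is truncated at high order.

\begin{proposition}\label{prop:annuli}
Let $\wh H$ be a $(\varphi,\nabla)$-module on an annulus $\rho_0\le|c|<1$ over $\wh L$. There is $\rho_1<1$ with the following property. Let $I'\subset I$ be nonempty compact intervals in the interior of a compact interval $I^+\subset(\rho_1,1)$. Let $H$ be a finite projective module with connection over $L\hot\O(I^+)$ which induces $\wh H|_{I^+}$. Then $\RG(I,\DR(H))\to\RG(I',\DR(H))$ is an isomorphism.
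\end{proposition}
\begin{proof}
Extend $L$ and choose $\phi$ with coefficients in $L$. Over $I^+$ close to $1$, it defines a finite \'etale cover by an annulus over some $L_j$, by Lemma \ref{lem:fet}. The trace splits the pullback on de Rham complexes. So we may assume that $\wh H=\O\otimes V$ near $I^+$, where $\theta=c\,d/dc$ acts on the vector space $V$ by a nilpotent operator $\mathsf N$.

Let $\mathsf N^m=0\ne\mathsf N^{m-1}$. By density, there is $v\in H$ whose expansion $\sum c^iv_i$ has $\mathsf N^{m-1}v_0\ne0$. Put
\[
v^{(l)}=\theta^{m-1}\prod_{i=1}^l(1-\theta^2/i^2)^m\,v .
\]
This operator kills $c^iv_i$ for $0<|i|\le l$ and sends $v_0$ to $\mathsf N^{m-1}v_0$. On the other terms its norm grows polynomially in $l$. Indeed, $\prod(1-X^2/i^2)$ is an integer-valued polynomial of degree $2l$, so its derivatives of fixed order are polynomially bounded on $\mathbb Z$. Hence on any smaller annulus, $v^{(l)}\to\mathsf N^{m-1}v_0$ geometrically over $\wh L$. Over a fixed $L_j$ we have the crude bound $\|v^{(l)}\|\le C^{l+1}$. By \eqref{eq:interp}, $v^{(l)}$ converges over some $L_{j'}$. The limit is horizontal. It generates a direct summand of the underlying module, because it does so over $\wh L$.

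By induction on the rank, $H$ is an iterated extension of trivial connections near $I$. For the trivial connection, both sides have cohomology $L\hot B$ and $(L\hot B)\,dc/c$, by termwise integration of overconvergent series.
\end{proof}

\subsection{Polydiscs}
\begin{para}\label{par:W}
Let $\Wb=\{\lambda_0<|s|<1,\ |t_1|<1,\dots,|t_e|<1\}$, a Berkovich space over $K$. An \emph{$L$-isocrystal} on $\Wb$ is a compatible system of finite projective $L\hot\O(V)$-modules with integrable $L$-linear connections, for affinoid $V\subset\Wb$. We require that its base change to $\wh L$ have a Frobenius structure for $(s,t)\mapsto(s^q,t^q)$ near $|s|=1$. For rational $0<\epsilon<1$, put
\[
\Wb(\lambda,\epsilon)=\{\lambda\le|s|<\lambda^\epsilon,\ |t_i|<\lambda^\epsilon\text{ for all }i\}.
\]
For $\epsilon'\le\epsilon$ this set is open in $\Wb(\lambda,\epsilon')$. A complex of sheaves $\mathcal F$ on $\Wb$ is \emph{negligible} if for every $\epsilon$ there are $\epsilon'\le\epsilon$ and $\lambda_1<1$ such that
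\[
H_c^*(\Wb(\lambda,\epsilon),\mathcal F)\longrightarrow H_c^*(\Wb(\lambda,\epsilon'),\mathcal F)
\]
is zero for all $\lambda\ge\lambda_1$. Negligible complexes are stable under extensions.
\end{para}

\begin{theorem}\label{thm:polydisc}
For every $L$-isocrystal $G$ on $\Wb$, the complex $\DR(G)$ is negligible.
\end{theorem}

We first study the twist used in the proof. Let $L'$ be the dagger field of $A\langle z_1,\dots,z_e\rangle$ at $\pf R[z]$. For a positive multiple $a$ of $p$, put
\[
W=\pi c^{-a}\sum\nolimits_iz_iw_i^{a+1}.
\]

\begin{lemma}\label{lem:twist}
Let $I\subset(0,1)$ be a compact interval and $S=L'\hot\O(I)$. Let $G$ be a finite projective $S\langle w_1,\dots,w_e\rangle$-module with commuting $S$-linear connections $\nabla_i$ along $\partial/\partial w_i$. Suppose that over $\wh L'$ the operator series $\exp(Xc^a\nabla_i)$ have radius of convergence greater than $1$. Put $\nabla'_i=\nabla_i+\partial W/\partial w_i$.
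\begin{enumerate}[(i)]
\item The module $H=G/\sum\nabla'_iG$ is finite projective over $S$. The Koszul complex of the $\nabla_i'$ is homotopy equivalent to $H[-e]$ by bounded $S$-linear maps.
\item For $\varrho$ close to $1$, the operator $\nabla'_i$ has a bounded inverse over $\varrho\le|w_i|\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\gamma=\pi(a+1)z_i$, and work first over $\wh L'$. We have
\[
\exp(Xc^a\nabla'_i)=\exp\bigl(W(w_i+c^aX)-W(w_i)\bigr)\exp(Xc^a\nabla_i)=\exp(\gamma w_i^aX)\sum\nolimits_jT_jX^j ,
\]
with $T_0=1$. The nonlinear terms in the exponent are divisible by $\pi c^a$. So $\|T_j\|\le C\eta^j$ for some $\eta<1$. Comparing the coefficients of $X^l$ gives
\[
(c^a\nabla'_i/\gamma)^l=w_i^{al}+\sum_{j=1}^l\binom lj\frac{j!}{\gamma^j}\,w_i^{a(l-j)}T_j .
\]
Since $|\binom lj|\le j|l|$ and $|j!/\pi^j|\le pj$, the last sum has norm at most $C|l|$. It is therefore as small as we wish when $l$ is a high power of $p$. It is a differential operator of finite order, so its norm is controlled by finitely many coefficient matrices. By \ref{par:dagger}, it remains small over some $L'_j$.

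This proves (ii). Next, multiplication by $w_i^{al}$ has a left inverse which is linear over $S'=S\langle w_{i'}:i'\ne i\rangle$ and has norm bounded independently of $l$. Hence $(\nabla'_i)^l$ is multiplication by $w_i^{al}$ followed by an $S'$-linear automorphism. It follows that $\nabla'_i$ is split injective. Its cokernel is a direct summand of the cokernel of $(\nabla'_i)^l$, so it is finite projective over $S'$. The other $\nabla_{i'}$ act on this cokernel and satisfy the hypothesis. Now (i) follows by induction on $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polydisc}]
We use induction on $e$. Let $\DR^{\log}(G)$ be the de Rham complex with logarithmic poles along $t_1\cdots t_e=0$. By taking residues, $\DR^{\log}(G)/\DR(G)$ is an iterated extension of shifted de Rham complexes on proper coordinate subspaces. It is thus negligible by induction, and zero if $e=0$.

Fix $\epsilon$ and an integer $N\ge2/\epsilon$. It suffices to prove that
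\[
H^*_c(\Wb(\lambda,\epsilon),\DR(G))\longrightarrow H^*_c(\Wb(\lambda,\epsilon/N),\DR^{\log}(G))
\]
vanishes for $\lambda$ close to $1$. By (F4), we may pass to the cover $s=c^N$. Put $w_i=t_i/c$ and $J=[\lambda^{1/N},\lambda^{\epsilon/N})$. On the cover we have open inclusions
\[
\Wb(\lambda,\epsilon)\subset U_1=\{|c|\in J,\ |w_i|<|c|\}\subset U_2=\{|c|\in J,\ |w_i|<1\}\subset\Wb(\lambda,\epsilon/N).
\]
We shall show that
\begin{equation}\label{eq:zero}
H^*_c(U_1,\DR(G))\longrightarrow H^*_c(U_2,\DR^{\log}(G))
\end{equation}
is zero.

\emph{Step 1: choice of $a$.} Consider $G$ over $\wh L$ on $\{\rho\le|c|<1,\ |w_i|\le1\}$, for some $\rho$ close to $1$. On the compact part $|c|\le\rho^{1/q}$, its Taylor series in $w$ converge with some radius $\eta_0>0$. By Frobenius, they converge on $\rho^{1/q^l}\le|c|\le\rho^{1/q^{l+1}}$ with radius $\eta_l$, where $\eta_{l+1}=\min(\eta_l^{1/q},p\eta_l)$. The sequence $\eta_l^{q^l}$ is eventually constant. So for large $a$, the hypothesis of Lemma \ref{lem:twist} holds on every compact interval in $[\rho,1)$.

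\emph{Step 2: the twisted complex is acyclic.} Let $\G'$ be the $L'$-linear de Rham complex in $(c,w)$ of $G\otimes_{\O_L}\O_{L'}$, with differential $\nabla+dW$. We claim that $\RG_c(U_2,\G')=0$ for $\lambda$ close to $1$.

Lemma \ref{lem:twist} gives a module $H$ with Gauss--Manin connection on each compact interval. Over $\wh L'$ these glue to a module $\wh H$ on $[\rho,1)$. Dwork's series $\exp(\pi(X^q-X))$ has radius of convergence greater than $1$. So $\exp(\varphi(W)-W)$ converges for $|c|$ close to $1$, and the twisted connection has a Frobenius structure there. By (F4), the induced horizontal map $\varphi^*\wh H\to\wh H$ is split injective. It is bijective because the ranks agree. Thus Proposition \ref{prop:annuli} applies to $\wh H$.

Let $I$ be the closure of $J$ and $I'$ its right endpoint. Over $I$ and over $I'$, the complex $\G'$ is acyclic on each intersection of the closed subsets $|w_i|=1$ of the closed polydisc, by Lemma \ref{lem:twist}(ii) and (F3). It is therefore acyclic on their union. By Lemma \ref{lem:twist}(i), $\RG_c(U_2,\G')$ is then a shift of the cone of $\RG(I,\DR(H))\to\RG(I',\DR(H))$. This proves the claim.

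Let $\G$ be the twisted de Rham complex in all the variables $(c,w,z)$, written with the forms $dz_i/z_i$. Filtering by the degree in these forms, we get $\RG_c(U_2,\G)=0$.

\emph{Step 3: a constant term map.} Each stage $L'_j$ has a bounded map $\ell$ to a stage of $L$, linear over the given constants from $L$, such that $\ell(1)=1$ and $\ell\circ z_i\partial_{z_i}=0$. Indeed, $L'_j$ is obtained by imposing $|g(z)|\ge\mu$ for a polynomial $g$ of Gauss norm $1$. Choose positive integer weights $n_i$ which separate its monomials. On the torus $|z_i|=\eta^{n_i}$, with $\eta<1$ close to $1$, a single monomial dominates $g$ and has size greater than $\mu$. By \ref{par:dagger}, $L'_j$ maps to the ring of this torus over a stage of $L$. Let $\ell$ be the constant term.

\emph{Step 4: factorization.} On $U_1$ we have $|w_i^{a+1}c^{-a}|<1$. So $e^{-W}$ converges there, and $\omega\mapsto e^{-W}\omega$ is a morphism $\DR(G)\to\G$ on $U_1$.

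On $U_2$, and at any given stage of $L'$, define a map $\G\to\DR^{\log}(G)$ by substituting
\[
\frac{dz_i}{z_i}\longmapsto a\frac{dc}c-(a+1)\frac{dw_i}{w_i}
\]
and applying $\ell$ to the coefficients. The substitution kills $dW$, and $\ell$ kills the derivatives $z_i\partial_{z_i}$. So this is a morphism of complexes. Since $\ell(e^{-W})=1$, the composite on $U_1$ is the natural inclusion.

By Step 2, any class in $H^*_c(U_1,\DR(G))$ dies in $H^*_c(U_2,\G)$ at some stage of $L'$. Choosing $\ell$ for that stage shows that \eqref{eq:zero} kills the class.
\end{proof}

\section{Coherence of overconvergent $F$-isocrystals}
\subsection{The Spencer complex}\label{ss:spencer}
\begin{para}
Let $E$ be an $F$-isocrystal on a stratum $(f;h,y)$. Multiplying $y$ by $f^p$, we assume that $y_j\in fA$. Fix $\lambda_0$ such that $E$ and its structures are defined over $\O_{\lambda_0}$, Lemma \ref{lem:est} holds for $\lambda\ge\lambda_0$, and $|\varpi|\lambda_0^{-C}<\lambda_0^p$.

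Let $\Delta\subset D^\dag$ be the commutative ring of operators in $\partial_1,\dots,\partial_n$ with constant coefficients. The \emph{Spencer complex} is the complex of right $D^\dag$-modules
\[
\Sp(E_\lambda)=(\Omega^\bullet_{\O_\lambda}\otimes E_\lambda)\hot_AD^\dag=(\Omega^\bullet_{\O_\lambda}\otimes E_\lambda)\hot\Delta,\qquad d=\nabla+\sum\nolimits_i\partial_i\,dx_i .
\]
The top cohomology of $\Sp(E)=\varinjlim\Sp(E_\lambda)$ is the right module associated with $\sp_+E$.

For a tuple $\xi$ of functions on a subset of $\M=\M(\O_{\lambda_0})$, let $\Sc_\xi$ be the complex $\Omega^\bullet\otimes E\otimes\O_\Delta$ with differential $\nabla+\sum\partial_i\,d\xi_i$. If $|\xi_i-\xi'_i|<1$ everywhere, then $\sum(\xi-\xi')^\alpha\partial^{[\alpha]}$ is an invertible section of $\O_\Delta$. Multiplication by it gives
\begin{equation}\label{eq:conj}
\Sc_\xi\simeq\Sc_{\xi'} .
\end{equation}
\end{para}

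\begin{theorem}\label{thm:spencer}
For $\lambda_0<\lambda<1$, the map $\varinjlim_{\lambda'<\lambda}\Sp(E_{\lambda'})\to\Sp(E)$ is a quasi-isomorphism.
\end{theorem}
\begin{proof}
We may adjoin $\pi$ to $K$, after replacing $\sigma$ by a power. By (F3), we must prove that $\RG(\M,\mathcal F)=0$, where $\mathcal F$ is the extension by zero of $\Sc_x$ from $\{\lambda\le|f|<1\}$.

\emph{Step 1: reduction to a tube.} Let $\red\colon\M\to\Spec R$ be the reduction map. Its image lies in $Z$ by Lemma \ref{lem:est}(i). It suffices to prove that $\RG_c(\red^{-1}(\pf),\mathcal F)=0$ for every $\pf$.

Indeed, $\red^{-1}(\Sigma)$ is compact whenever $\Sigma$ is stable under generization. Given a nonzero class on $\M$, Zorn's lemma and the continuity of cohomology provide a minimal such $\Sigma$ over which it is nonzero. Let $\pf$ be maximal in $\Sigma$. The vanishing at $\pf$ shows that the class is still nonzero over $\Sigma-\{\pf\}$, a contradiction.

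So fix $\pf\in Z\cap V(f)$, the other primes being trivial, and put $\T=\red^{-1}(\pf)$.

\emph{Step 2: moving toward the boundary.} Let $\beta_1,\dots,\beta_r\in A$ lift a $p$-basis of the residue field at $\pf$, and write $\dim\O_{Z,\pf}=e+1$. Then $r+e+1=\delta$. Choose $u_1,\dots,u_e\in A$ such that $(f,u)$ is a system of parameters of $\O_{Z,\pf}$, and put
\begin{equation}\label{eq:st}
s=f^p(1+y_\delta),\qquad t_i=u_i^p+y_{r+i}\quad(1\le i\le e).
\end{equation}
This is again a system of parameters. Let $\psi=(s,t)$ be the induced map from $\T$ to the open unit polydisc over $K$. Put $\T(\lambda,\epsilon)=\psi^{-1}\Wb(\lambda^p,\epsilon)$. As $\epsilon\to0$, these sets form an open exhaustion of $\T(\lambda)=\T\cap\{|f|\ge\lambda\}$.

Any class in $H^*_c(\T(\lambda),\Sc_x)$ comes from some $\T(\lambda,\epsilon)$. By Lemma \ref{lem:est}(iii), the preimage of this set under $\varphi^l$ is $\T(\lambda^{1/q^l},\epsilon)$, and $\varphi^l$ is a cover of the kind considered in (F4). So pullback by $\varphi^l$ is injective on cohomology. Since $\varphi^{l*}E\simeq E$, it suffices to show that
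\begin{equation}\label{eq:goal}
H^*_c(\T(\lambda^{1/q^l},\epsilon),\Sc_{\varphi^l(x)})\longrightarrow H^*_c(\T(\lambda^{1/q^l}),\Sc_{\varphi^l(x)})
\end{equation}
is zero for large $l$. From now on we may therefore work as close to $|f|=1$ as we wish.

\emph{Step 3: good coordinates.} By (F4), we may adjoin $p$-th roots $v_j$ of $y_1,\dots,y_r$. Put $b_j=\beta_j+v_j$. Modulo $\varpi$ we have
\[
d(v_j^p-y_j)=-dy_j,\qquad dt_i=dy_{r+i},\qquad ds=f^pdy_\delta,\qquad db_j=dv_j+d\beta_j .
\]
So the cover is a stratum of $A\langle v\rangle$, with equations $(h,v_j^p-y_j)$ and coordinates $(b,s,t)$. The preimage of $\T$ is the tube of the prime $(\pf,v)$, which has the same residue field. After renaming, we may assume that the coordinates of the stratum are $(b,s,t)$, where $b$ lifts a $p$-basis of the residue field at $\pf$. We keep $\Delta$ and the twists $\varphi^l(x)$ unchanged.

Let $\tau$ and $L$ be as in \ref{par:dagger}. Lemma \ref{lem:est}(iv), applied to the strata $(g;\tau,b)$, gives a map $\iota\colon L\to\Gamma(\T,\O)$. The differentials of its values lie in the span of the $db_j$. For $a\in A$ with image $\bar a\in L$, we have $|a-\iota(\bar a)|<1$ on $\T$. By \eqref{eq:conj}, we may replace $\varphi^l(x)$ by $\iota(\bar x)^{q^l}$. Now filter the complex by the degree in the $db_j$. The twist disappears on the graded pieces. They are sums of shifts of the Koszul complex $\mathcal K^\bullet$ of $\nabla_s,\nabla_{t_1},\dots,\nabla_{t_e}$ on $E\otimes\O_\Delta$, which does not depend on $l$. Thus \eqref{eq:goal} vanishes for large $l$ once we know that $\psi$ is topologically proper and $\mathbb R\psi_*\mathcal K^\bullet$ is negligible.

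\emph{Step 4: pushing forward to the polydisc.} Let $V$ be a rational affinoid in the open polydisc on which $|s|$ is close to $1$. Since $(s,t)$ is a system of parameters, $\psi^{-1}(V)$ is cut out in $\M$ by the conditions $(s,t)\in V$ and $|g|=1$ for $g\notin\pf$. It is therefore compact, and $\psi$ is proper. By compactness, there is $\varrho<1$ such that $|\tau_i|<\varrho$ on $\{(s,t)\in V,\ |g|\ge\mu\}$ for large $j=(g,\mu)$. By Lemma \ref{lem:est}(iv), the ring of this rational set is
\[
\mathcal C_j=(L_j\hot\O(V))\langle\tau/\varrho\rangle\big/\bigl(h(\tau),\ s(\tau)-s,\ t(\tau)-t\bigr).
\]
There are as many equations as variables. The Jacobian is invertible, since $(h,b,s,t)$ and $(\tau,b)$ are both coordinate systems. By Lemma \ref{lem:fet}, $\mathcal C_j$ is finite \'etale over $L_j\hot\O(V)$. So $E\otimes\mathcal C_j$ defines a finite projective $\O_L$-module $G$ with connection. By (F3), $\mathbb R\psi_*\mathcal K^\bullet=\DR(G)$, with $B=\Delta$.

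It remains to give $G$ a Frobenius structure over $\wh L$. This base change amounts to replacing $A$ by its completion $\O_{\wh L}[[\tau]]$ at $\pf$. Consider the Frobenius lift attached to $(h,b,s,t)$, and compute it by \eqref{eq:frob} from the lift attached to $(\tau,b)$. Both lifts send $b$ to $b^q$, and $\partial_h,\partial_s,\partial_t$ kill $\wh L$. So they agree on $\wh L$. Our lift therefore covers the standard Frobenius of the polydisc over $\wh L$. Both maps are free on the same monomials in $(b,s,t)$, by Lemma \ref{lem:est}(iii). Hence the Frobenius structure of $E$ is also one of $G$. So $G$ is an $L$-isocrystal, and Theorem \ref{thm:polydisc} finishes the proof.
\end{proof}

\subsection{Finite presentation}
\begin{theorem}\label{thm:coh}
For every $F$-isocrystal $E$ on a stratum, $\sp_+E$ is a coherent $D^\dag$-module.
\end{theorem}
\begin{proof}
We work with the right module $M=H^\delta(\Sp(E))$, and trivialize $\Omega^\delta$ by $dy$. Let $M(\lambda,m)$ be the image of $E_\lambda\hot_AD_m$ in $M$. The kernel is closed, by (F1) applied at a larger $\lambda$. So $M(\lambda,m)$ is a Banach $D_m$-module.

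Fix $\lambda_0<\lambda<\lambda'<1$. By Theorem \ref{thm:spencer}, the map $H^\delta(\Sp(E_\lambda))\to M$ has a $D^\dag$-linear section. In particular $M=\bigcup_mM(\lambda,m)$. By (F2), $E_{\lambda'}$ maps continuously to $N=M(\lambda,m)$ for some $m$.

The unit ball of $E_\lambda$ is topologically spanned over $A$ by elements $\gamma_lf^{-l}e_i$, where the $e_i$ are finitely many generators and $\gamma_l\in K$, $|\gamma_l|\le\lambda^l$. Let $N^\circ$ be the lattice in $N$ topologically generated by these elements over the unit ball of $D_m$. They tend to zero in $E_{\lambda'}$, so almost all of them lie in $\varpi N^\circ$. By Nakayama's lemma for complete modules, $N$ is finitely generated over $D_m$.

For $m'\ge m$, the map $E_\lambda\to N$ extends to a bounded map $E_\lambda\hot_AD_{m'}\to N\otimes_{D_m}D_{m'}$. By continuity it kills the image of the Spencer differential. Hence $H^\delta(\Sp(E_\lambda))\to M$ factors through the coherent module $N\otimes_{D_m}D^\dag$. The section makes $M$ a direct summand of this module.
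\end{proof}

\section{Holonomicity}
\subsection{The case of isocrystals}
\begin{proposition}\label{prop:open}
If $E$ is an $F$-isocrystal on an open stratum, then $\sp_+E=E$ is holonomic.
\end{proposition}
\begin{proof}
We may assume that $n\ge1$ and that $R$ is a domain in which $f\ne0$. For a high power $N$ of $p$, put
\[
B_1=A\langle T_1\rangle/(f^NT_1-p^3),\qquad B=A\langle T\rangle/(f^NT-p^2),
\]
and map $B_1$ to $B$ by $T_1\mapsto pT$. The $\partial_i$ extend to both rings. Explicitly, $\partial_iT=-(N/p^2)f^{N-1}\partial_i(f)T^2\in pB$, and similarly for $T_1$.

For large $N$, the module $E$ has a model over $B_{1,K}$ on which the $\nabla_i$ are power-bounded. This model contains a finitely generated $B_1$-lattice $\Lambda_1$ stable under $\nabla$. Give $\Lambda=B\otimes_{B_1}\Lambda_1$ the twisted connection $\nabla+d(x_1T)$. With $\Lambda_0=\Lambda_1/(\varpi,T_1)$, a finite $R$-module, we have
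\[
\Lambda/\varpi=\Lambda_0\otimes_RR[T]/(f^NT).
\]
Here $\partial_1$ acts as $\nabla_1+T$, and $\partial_i$ acts as $\nabla_i$ for $i\ge2$. So the degree in $T$ is a good filtration of level $0$. The characteristic variety lies in $\{f\xi_1=\xi_2=\dots=\xi_n=0\}$, which has codimension $n$. Thus $D^\dag\otimes_{D_0}\Lambda_K$ is holonomic.

The function $u=\exp(x_1T)$ is a unit of $A_\lambda$ for $\lambda$ close to $1$. The map $v\mapsto uv$ is horizontal, so it induces a map $D^\dag\otimes_{D_0}\Lambda_K\to E$. The subspace $u\Lambda_K$ is dense in $E_\lambda$. By Theorem \ref{thm:coh} and Lemma \ref{lem:bc}, $E_\lambda$ maps continuously into a finitely generated $D_m$-submodule of $E$. In that module, $D_mu\Lambda_K$ is closed by (F1), so it contains $E_\lambda$. Hence our map is surjective, and $E$ is holonomic.
\end{proof}

\begin{theorem}\label{thm:hol}
For every $F$-isocrystal $E$ on a stratum, $\sp_+E$ is holonomic.
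\end{theorem}
\begin{proof}
By \ref{par:hol} and Lemma \ref{lem:bc}, we may assume that $A$ is complete local, with closed point $\pf\in Z$ and residue field $\kappa$. If $f$ is a unit, Lemma \ref{lem:kash} applies. Otherwise, take $\beta$ and $(s,t)$ as in \eqref{eq:st}, and now put $b_j=\beta_j^p+y_j$. Since $db_j=dy_j$ modulo $\varpi$, the family $(b,s,t)$ is a coordinate system on the stratum.

Let $\V_0$ be a complete discrete valuation ring over $\V$ with uniformizer $\varpi$ and residue field $\kappa^p$. Take as its coordinates lifts $b_j$ of the $p$-basis $\beta_j^p$. By formal \'etaleness, there is a local homomorphism $A^0=\V_0[[s,t]]\to A$ which respects the names of the coordinates. The ring $\O(Z)$ is finite over $A^0/\varpi$, because $(s,t)$ is a system of parameters and $[\kappa:\kappa^p]$ is finite. Moreover, $s$ is $f^p$ times a unit. By Lemma \ref{lem:est}(i) and successive approximation, lifts of generators of $\O(Z)$ generate $\O_\lambda$ over $A^0_K\langle\lambda^p/s\rangle$ for $\lambda$ close to $1$.

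The two rings have the same coordinates. So their derivations and Frobenius lifts are compatible, and the Frobenius lifts have the same monomial basis. Restriction of scalars therefore turns $E$ into an $F$-isocrystal on the open stratum $s\ne0$ of $A^0$. Let $G$ be its pullback to the open stratum $f\ne0$ of $A$. Multiplication gives a horizontal surjection $G/hG\to E$. It thus suffices to treat $G/hG$.

Let $G'$ be the restriction of $G$ to the open stratum $fh_1\cdots h_\nu\ne0$. It is holonomic by Proposition \ref{prop:open}. By Lemma \ref{lem:est}(iv) and the Taylor isomorphism of $G$, a section of $G'$ has an expansion $\sum_{\alpha\in\mathbb Z^\nu}g_\alpha h^\alpha$ on a torus $|h_i|=\varrho$ close to $1$, with $g_\alpha\in G/hG$. The polar part
\[
\sum g_\alpha h^\alpha\longmapsto\sum_{\alpha\ge0}(-1)^{|\alpha|}\partial_h^{[\alpha]}\otimes g_{-\alpha-(1,\dots,1)}
\]
is a $D^\dag(f)$-linear map $G'\to\sp_+(G/hG)$. Its image contains the generators $1\otimes g$. So the target, which is coherent by Theorem \ref{thm:coh}, is holonomic.
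\end{proof}

\subsection{D\'evissage}\label{ss:D}
\begin{theorem}\label{thm:D}
Let $M$ be a finitely presented $D^\dag(f)$-module with a Frobenius structure such that $M|_U$ is holonomic. Then $M$ is a holonomic $D^\dag$-module.
\end{theorem}
\begin{proof}
Call a $D^\dag(f)$-module $N$ \emph{good} if it is holonomic over $D^\dag$ and $D^\dag(f)\otimes_{D^\dag}N=N$. By flatness, good modules are stable under kernels, cokernels and extensions. They have resolutions by finite free $D^\dag(f)$-modules which remain exact on $U$.

We show that $M$ is good by noetherian induction on the support of $M|_U$. If it is empty, then $M=0$ by \ref{par:spread}. Otherwise, choose a multiple $g$ of $f$ such that the support meets $g\neq0$ in a nonempty irreducible stratum. By Lemma \ref{lem:generic}, we may assume that $M'=D^\dag(g)\otimes_{D^\dag(f)}M$ is of the form $\sp_+E$. Then $M'$ is good, by Theorem \ref{thm:hol} and Lemma \ref{lem:bc}.

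The map $M\to M'$ commutes with Frobenius and is an isomorphism where $g\ne0$. Its cokernel satisfies the hypotheses and has smaller support, so it is good. Hence its image is good. Using a resolution of the image, we see that the kernel is finitely presented, and that its restriction to $U$ is the kernel of $M|_U\to M'|_U$. So the kernel is good by induction, and $M$ is good.
\end{proof}

By Lemma \ref{lem:bc}, the $\D^\dag(^\dag T)_\Qb$-module associated with $M$ is also the $\D^\dag_\Qb$-module associated with $M$. This proves the coherence and holonomicity in Theorem \ref{thm:A}. Applying Theorem \ref{thm:D} to $D^\dag(f)\otimes_{D^\dag}M$, and using \ref{par:D} and \ref{par:hol} for duality, we obtain:

\begin{corollary}\label{cor:loc}
The category $D^b_{\mathrm{hol},F}(\Pf)$ is stable under $(^\dag T)$ and under duality.
\end{corollary}

\section{Six operations}
Pullbacks and tensor products commute with Frobenius pullback by Taylor series. Pushforwards then commute with it by Frobenius descent, as in \cite[\S4]{Ber00}. So we need only prove that these operations send holonomic modules with Frobenius structure to bounded complexes with holonomic cohomology.

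\subsection{Pullbacks and tensor products}
\begin{proposition}\label{prop:pull}
The categories $D^b_{\mathrm{hol},F}$ are stable under $u^!$ for every morphism $u$ of $p$-smooth formal schemes, and under tensor products.
\end{proposition}
\begin{proof}
The question is local. First let $h$ be one of the coordinates of a chart, and let $M$ be holonomic with a Frobenius structure. By Corollary \ref{cor:loc} and Lemma \ref{lem:kash}, the kernel and cokernel of $M\to D^\dag(h)\otimes M$ are $i_+N_0$ and $i_+N_1$, where $N_0$ and $N_1$ are holonomic with Frobenius structures. As $h$ is bijective on $D^\dag(h)\otimes M$, the kernel and cokernel of $h$ on $M$ are $N_0$ and $N_1$. By iteration, we get stability under restriction to the zero locus of several coordinates.

Now let $u\colon A\to A'$ be any morphism of charts, and put $A''=A'[[w_1,\dots,w_n]]$. Then $u$ factors as
\[
A\longrightarrow A''\longrightarrow A''/(w)=A',\qquad a\longmapsto\sum u(\partial^{[\alpha]}a)\,w^\alpha .
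\]
The chart $A''$ has the coordinates $(x',w)$, where $x'$ denotes those of $A'$, so the second map has been treated. It also has the coordinates $(x',u(x)+w)$, so the first map sends $x$ to part of a coordinate system.

At any prime of a ring with a finite $p$-basis, elements of the maximal ideal are part of a regular system of parameters if and only if their differentials are linearly independent. Hence $R\to R''$ sends regular systems of parameters to parts of such systems, and it is flat. So $A''\hot_A-$ is exact on finitely generated $D_m$-modules. It sends $D_m$ to $D_m''/\sum D_m''\partial_{x'}$, and therefore preserves coherence. The characteristic variety of the result lies in the preimage of the original one, intersected with $\xi'=0$. Thus holonomicity is preserved.

For tensor products, take $A'=A$ and let $p_1,p_2\colon A\to A''$ be the two resulting maps. The tensor product of $M$ and $N$ is the derived restriction to $w=0$ of
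\[
M\boxtimes N=D^\dag_{A''}\otimes^{\mathbb L}_{D^\dag\otimes_KD^\dag}(M\otimes_KN).
\]
At a prime of $R''$, regular systems of parameters pulled back by $p_1$ and by $p_2$ together form part of a regular system of parameters, by the same criterion. By the local flatness criterion, modules pulled back by $p_1$ are then Tor-independent of modules pulled back by $p_2$. Applying this to lattices modulo $\varpi$ at each level, we see that $M\boxtimes N$ is a single coherent module. Its characteristic variety lies in the intersection of the preimages of those of $M$ and $N$. The same criterion on the cotangent spaces shows that this intersection has codimension at least $2n$. So $M\boxtimes N$ is holonomic, and the first paragraph applies.
\end{proof}

\subsection{Pushforwards}\label{ss:push}
A \emph{point} of a chart $A$ is a morphism $v\colon A\to\mathcal W=\V\otimes_{W(k)}W(\kappa)$, where $\kappa$ is a perfect field over $k$. Note that $\mathcal W$ is a chart with no coordinates.

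\begin{lemma}\label{lem:fibers}
Let $Q$ be a bounded coherent complex with a Frobenius structure. Its cohomology is holonomic if and only if $v^!Q$ has finite dimensional cohomology for every point $v$.
\end{lemma}
\begin{proof}
Necessity is part of Proposition \ref{prop:pull}. For the converse, we use noetherian induction on the support. Choose an irreducible stratum $(g;h,y)$ which equals the support where $g\ne0$. By Lemma \ref{lem:kash}, $D^\dag(g)\otimes H^j(Q)=i_+N^j$.

Let $\mathcal K$ be the completed fraction field of $\O_1$, and take a point $v$ which factors through its ring of integers. Up to shift, the cohomology of $v^!Q$ is obtained from $\varinjlim_m\mathcal K\hot_{\O_1}N^j_m|_U$ by completed extension of scalars. So this colimit has finite dimension. Its generators therefore satisfy a monic differential equation in each $\partial_{y_i}$. These equations hold at some level $m$, where they force $\mathcal K\hot_{\O_1}N^j_m|_U$ to have finite dimension. After shrinking the stratum, $N^j|_U$ is thus holonomic.

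By Theorem \ref{thm:D}, $D^\dag(g)\otimes Q$ has holonomic cohomology, and so it has finite dimensional fibers. The cone of $Q\to D^\dag(g)\otimes Q$ then satisfies the hypotheses and has smaller support.
\end{proof}

\begin{proposition}\label{prop:push}
The categories $D^b_{\mathrm{hol},F}$ are stable under projective pushforwards.
\end{proposition}
\begin{proof}
A closed immersion is locally a stratum with $f=1$, so Lemma \ref{lem:kash} applies. It remains to treat the projection $u\colon\wh{\mathbb P}^N_A\to\Spf A$. Let $M$ be holonomic with a Frobenius structure. By Serre's theorems applied to a lattice at finite level, $M$ has a left resolution by finite sums of modules $\D^\dag_\Qb\otimes\O(l)$. For these, $u_+$ is $D^\dag\otimes_A\RG(\omega_u(l))$, which is coherent and commutes with every base change. Since $u_+$ has finite cohomological amplitude, the same holds for $u_+M$.

Thus $v^!u_+M$ is the pushforward to $\Spf\mathcal W$ of the pullback of $M$ to $\wh{\mathbb P}^N_{\mathcal W}$. This pullback is bounded and coherent by Proposition \ref{prop:pull}. So its pushforward has finite dimensional cohomology, and Lemma \ref{lem:fibers} applies.
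\end{proof}

\subsection{Overholonomicity}
\begin{proof}[End of the proofs of Theorems \ref{thm:A} and \ref{thm:B}]
Theorem \ref{thm:B} is the combination of Corollary \ref{cor:loc} and Propositions \ref{prop:pull} and \ref{prop:push}.

A complex is overholonomic if it remains coherent after any finite sequence of smooth extraordinary pullbacks, localizations outside divisors and duals \cite{Car09}. By Theorem \ref{thm:B}, every object of $D^b_{\mathrm{hol},F}(\Pf)$ has this property. By Lemma \ref{lem:bc}, the localizations are also coherent as inductive systems, which is the form of the definition used in \cite{Liu26b}. The module of Theorem \ref{thm:A} lies in $D^b_{\mathrm{hol},F}(\Pf)$ by Theorem \ref{thm:D}.
\end{proof}

\begin{remark}
Extension of the perfect field $k$ is a special case of pullback, whenever the resulting formal scheme is noetherian. So our objects remain overholonomic after such base changes.
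\end{remark}

\begin{remark}
The local cohomology functor $\mathbb R\underline\Gamma^\dag_Y$ of a locally closed subset $Y\subset P$ is an iterated cone of localizations, so it preserves $D^b_{\mathrm{hol},F}$. Consequently, the formulas of \cite[Definition 6.2.4]{Liu26b} give six operations on the complexes supported on such subsets, for projective morphisms of the ambient $p$-smooth formal schemes. Over $\V[[t]]$, the resulting categories are known not to depend on the projective embedding \cite{Car21,Liu26b}. We do not study this independence over a general base, nor pushforwards by proper morphisms which are not projective.
\end{remark}

\end{document}
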